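\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem,times}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tO}{\widetilde{O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
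\newtheorem{corollary}[theorem]{Corollary}

\title{Jeu de taquin forests, the Brownian web, \\
and a quantitative inverse of the infinite RSK correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Romik and Śniady showed that the trees in the \emph{jeu de taquin forest} of a
Plancherel-random infinite Young tableau have asymptotic directions, and that
these are the terms of the i.i.d.\ sequence from which the RSK correspondence
builds the tableau. We prove a sharp quantitative form of this theorem. The
trees meeting the first $t$ boxes correspond to the first letters of the words
in a Knuth class. Their number is almost surely asymptotic to $Kt^{1/4}$, where
$K=4\sqrt{6/\pi}\,\Gamma(3/4)/\Gamma(1/4)$, and their directions have an
explicit limiting density and Rayleigh spacings. Each tree approaches its
direction according to a law of the iterated logarithm, and around every fixed
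interior direction the rescaled forest converges to the Brownian web. This
solves several problems posed by Romik and Śniady.
\end{abstract}

\section{Introduction}

\subsection{The jeu de taquin forest and the inverse RSK map}

We start with the setting of \cite{RS15,RS26}. Let $z_1,z_2,\ldots$ be
independent and uniform on $[0,1]$. The Robinson--Schensted--Knuth (RSK)
correspondence sends the word $z_1\cdots z_n$ to an insertion tableau $P_n$ and
a recording tableau $Q_n$ of a common shape $\lambda^{(n)}$. The recording
tableaux extend one another, and almost surely their union
$T=(T_b)_{b\in\N_0^2}$ fills the quadrant. This is the \emph{Plancherel-random
infinite Young tableau}.

Draw an edge from each box $(x,y)$ to whichever of $(x+1,y)$ and $(x,y+1)$ has
the smaller entry. The resulting graph is the \emph{jeu de taquin forest}, and
the directed path from a box $b$ is the \emph{trajectory} of $b$. For
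$n\ge T_b$, the \emph{position at time $n$} of this trajectory is its last box
with entry at most $n$. It is a convex corner, that is, a removable box, of
$\lambda^{(n)}$.

Directions are measured as follows. The Russian coordinates of $b=(x,y)$ are
$u(b)=x-y$ and $v(b)=x+y$. For $|u|\le2$ and $z\in[0,1]$ put
\begin{gather*}
F(u)=\frac1{2\pi}\int_{-2}^u\sqrt{4-s^2}\,ds,\qquad q_z=F^{-1}(1-z),\\
\Omega(u)=\frac2\pi\Big(u\arcsin\frac u2+\sqrt{4-u^2}\Big).
\end{gather*}
The \emph{RSK-angle} $\alpha(b)$ is the number $\alpha\in[0,1]$ for which
$(u(b),v(b))$ is a positive multiple of $(q_\alpha,\Omega(q_\alpha))$. At the
origin we give it an arbitrary value.

\begin{theorem}[Romik and Śniady {\cite[Theorems~1.1--1.3]{RS26}}]
\label{thm:RS}
Almost surely, in each tree $\tau$ of the forest the angle $\alpha(b)$ has a
limit as $b\to\infty$, called the direction of $\tau$. Sending a tree to its
direction is a bijection from the set of trees onto $\{z_1,z_2,\ldots\}$. The
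tree containing the origin has direction $z_1$.
\end{theorem}

They also recover the index $n$ of the tree with direction $z_n$, as its
lifetime under iterated jeu de taquin slides.

\subsection{The forest at finite time and key results}

Theorem~\ref{thm:RS} describes the forest at infinity. It does not say which
input values are represented among the first $t$ boxes, how many of them there
are, or how accurately a box indicates the direction of its tree. We answer
these three questions.

Write $Z(b)$ for the direction of the tree containing $b$, and set
\[
\cZ_t=\{Z(b):T_b\le t\},\qquad N(t)=|\cZ_t|.
\]
Thus $N(t)$ counts the trees that meet $\lambda^{(t)}$. In the language of
\cite{RS26}, it is the number of cusps with bifurcation time at most $t$.
Recall that two words are \emph{Knuth equivalent} if they have the same
insertion tableau.

\begin{theorem}[The inverse RSK map at finite time]
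\label{thm:knuth}
Almost surely, for every $t\ge1$, the set $\cZ_t$ consists of the first letters
of the words that are Knuth equivalent to $z_1\cdots z_t$.
\end{theorem}

The remaining results involve two functions of $z\in(0,1)$:
\[
\sigma(z)=\frac{(4-q_z^2)^{3/4}}{\sqrt{12\pi}},\qquad
\varrho(z)=\frac1{\sqrt\pi\,\sigma(z)}=\frac{\sqrt{12}}{(4-q_z^2)^{3/4}}.
\]
For $\zeta\in\cZ_t$, let $\zeta^+$ be the next larger element of $\cZ_t$, or
$1$ if there is none.

\begin{theorem}[Number, directions and spacings of the trees]
\label{thm:count}
Almost surely and in $L^1$,
\[
\lim_{t\to\infty}\frac{N(t)}{t^{1/4}}=K:=\int_0^1\varrho(z)\,dz
=4\sqrt{\frac6\pi}\;\frac{\Gamma(3/4)}{\Gamma(1/4)}=1.868372\ldots
\]
Moreover, almost surely, the empirical distribution of the pairs
\[
\big(\zeta,\ t^{1/4}\varrho(\zeta)(\zeta^+-\zeta)\big),\qquad\zeta\in\cZ_t,
\]
converges weakly to the product measure
\[
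\frac{\varrho(z)}K\,dz\ \otimes\ \frac\pi2\,s\,e^{-\pi s^2/4}\,ds
\qquad\text{on }(0,1)\times(0,\infty).
\]
\end{theorem}

The growth rate $t^{1/4}$ with a constant near $1.87$, the accumulation of
directions at the axes, and the fit to the Rayleigh density were observed
numerically in \cite[Sections~6.1--6.2]{RS26} and left as open problems. A
comment in the source file of that paper lists conjectural decimal digits of
$K$, which agree with those above. The accumulation at the axes is explained by
$\varrho(z)=\varrho(1-z)\sim(\pi z)^{-1/2}$ as $z\to0$.

Next we determine the exact rate of the convergence in Theorem~\ref{thm:RS}.

\begin{theorem}[Law of the iterated logarithm for trees]
\label{thm:lil}
Almost surely, for every tree $\tau$, with direction $z$, and for both choices
of sign,
\[
\limsup_{b\in\tau,\ T_b\to\infty}\
\pm\frac{T_b^{1/4}\,(\alpha(b)-z)}{\sqrt{2\log\log T_b}}=\sigma(z).
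\]
The same holds when $b$ is restricted to any one trajectory in $\tau$.
\end{theorem}

Finally, we identify the scaling limit of the forest, which
\cite[Section~6.1]{RS26} predicted to be a system of coalescing Brownian
motions. Fix $z\in(0,1)$. For a large parameter $t$, represent a trajectory
that is in the box $b$ at time $n$ by the space-time point
\begin{equation}\label{eq:scaling}
(y,s)=\Big(\frac{t^{1/4}(\alpha(b)-z)}{\sigma(z)},\ -\sqrt{t/n}\Big).
\end{equation}
After linear interpolation, a trajectory observed from any given time onwards
becomes a continuous path ending at time $s=0$. Let $\cW^t$ be the set of these
paths, and for $s<0$ let
\[
\xi^t_s=\big\{t^{1/4}(\zeta-z)/\sigma(z):
\zeta\in\cZ_{\lfloor t/s^2\rfloor}\big\}.
\]

Extend each path as a constant before its starting time. The distance between
two paths is their uniform distance plus the distance between their starting
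times. The \emph{Brownian web} $\cW$, run until time $0$, is the closure of a
family of coalescing standard Brownian motions started from a countable dense
subset of $\R\times(-\infty,0)$ \cite{Arr79,FINR04}. Let $\xi_s$ be the locally
finite set of endpoints of its paths from $\Q\times\{s\}$.

We say that sets of paths $\mathcal A^t$ converge \emph{locally} to
$\mathcal A$ if the following holds for every compact
$\mathcal K\subset\R\times(-\infty,0)$ and $\epsilon>0$: for large $t$, each
path of either set that starts in $\mathcal K$ is within $\epsilon$ of a path
of the other set.

\begin{theorem}[Convergence to the Brownian web]
\label{thm:web}
For each $z\in(0,1)$, the sets $\cW^t$ converge in distribution to $\cW$ with
respect to local convergence. Jointly with this, for any finitely many $s<0$,
the point processes $\xi^t_s$ converge in distribution to $\xi_s$ in the vague
topology.
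\end{theorem}

In particular, the local limit of $\cZ_t$ is the Pfaffian point process
described by Tribe and Zaboronski \cite{TZ11}.

\subsection{Related work}

Marciniak and Śniady \cite{MS24} computed the cumulants of the threshold for
Schensted insertion into a random tableau of given shape. We identify the
direction of a corner with such a threshold, and then use their first two
cumulants. In \cite{MS23} they proved Gaussian fluctuation results for a single
insertion, leaving the Plancherel case conjectural. Corollary~\ref{cor:second}
below establishes the Brownian behaviour of the second class particle predicted
in their Conjecture~1.8.

Urbán \cite{Urb26} proved a strong law for the number of components of the
Pólya web. As he does, we count neighbouring paths that never merge. His proof
uses the independence of the edges, which the jeu de taquin forest lacks.

The local and pointwise behaviour of Plancherel-random diagrams was studied in
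\cite{BOO00,BS06}. The estimates we need concern the transition measure, and we
obtain them by adapting the method of characteristics that Huang and Landon
\cite{HL19} used for Dyson Brownian motion. The idea of excluding extra paths
in a web limit by a first moment computation is due to Newman, Ravishankar and
Sun \cite{NRS05}.

\subsection{Structure of the paper}

The proofs rest on one observation: the mass that Kerov's transition measure
places on one side of a trajectory is a martingale, and its limit is the
direction of the trajectory. Section~\ref{sec:exact} proves this together with
Theorem~\ref{thm:knuth}, and involves no asymptotics. Section~\ref{sec:local}
gives a local semicircle law for the transition measure.
Section~\ref{sec:single} treats one trajectory and proves
Theorem~\ref{thm:lil}. Section~\ref{sec:pairs} treats neighbouring trajectories
and proves Theorem~\ref{thm:count}. Theorem~\ref{thm:web} is proved in
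Section~\ref{sec:web}, and Section~\ref{sec:open} lists some open problems.

\section{Directions, Knuth classes, and the transition measure}
\label{sec:exact}

\subsection{The direction of a corner}

We use three classical facts about words with distinct letters; see
\cite[Sections~1.1, 3.2 and A.1]{Ful97}. Transposition is denoted by $\top$.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f:bump} If $y$ and then $y'$ are row inserted into a tableau, the
second new box has a smaller $u$-coordinate than the first if and only if
$y'<y$.
\item\label{f:restrict} Deleting all letters outside a given interval preserves
Knuth equivalence.
\item\label{f:reverse} If a word has tableaux $(P,Q)$, its reversal has
tableaux $(P^\top,\operatorname{evac}(Q)^\top)$. Here evacuation is an
involution on the standard tableaux of each shape, and the largest entry of
$\operatorname{evac}(Q)$ lies in the last box of the jeu de taquin path of $Q$.
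\end{enumerate}

\begin{proposition}[The direction of a corner]
\label{prop:corner}
Almost surely, for every $t$ and every convex corner $c$ of $\lambda^{(t)}$,
the direction $Z(c)$ is the letter ejected from $P_t^\top$ by reverse row
insertion from the box $c^\top$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:corner} and
Theorem~\ref{thm:knuth}]
Almost surely, Theorem~\ref{thm:RS} holds for all of the countably many
sequences obtained by permuting finitely many of the $z_n$. Let
$\mathbf w=w_1\cdots w_t$ be Knuth equivalent to $z_1\cdots z_t$, with
recording tableau $Q$, and let $c$ be the last box of the jeu de taquin path of
$Q$. By \ref{f:reverse}, every convex corner of $\lambda^{(t)}$ arises from
some such word.

The infinite tableau of $(w_1,\ldots,w_t,z_{t+1},z_{t+2},\ldots)$ equals $Q$ on
$\lambda^{(t)}$ and equals $T$ elsewhere. Its trajectory from the origin
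therefore reaches $c$ and then follows the trajectory of $c$ in $T$. By
Theorem~\ref{thm:RS}, $Z(c)=w_1$. Every tree meeting $\lambda^{(t)}$ contains a
convex corner of $\lambda^{(t)}$, so Theorem~\ref{thm:knuth} follows.

When the reversal of $\mathbf w$ is inserted, the last letter is $w_1$. By
\ref{f:reverse}, this letter creates the box $c^\top$ and produces the tableau
$P_t^\top$. This proves the proposition.
\end{proof}

\subsection{Two martingales}

Let $\cF_n$ be the $\sigma$-algebra generated by $Q_n$. We write
$\E_n=\E[\,\cdot\mid\cF_n]$ and $\Delta Y_n=Y_{n+1}-Y_n$. Let $X_n$ be the
$u$-coordinate of the box with entry $n$.

The $u$-coordinates $x_i$ of the addable boxes of $\lambda^{(n)}$ interlace
with the $u$-coordinates $y_j$ of its convex corners. Kerov's \emph{transition
measure} $\mu_n$ is defined by
\begin{equation}\label{eq:G}
G_n(w)=\frac{\prod_j(w-y_j)}{\prod_i(w-x_i)}=\sum_x\frac{\mu_n(x)}{w-x}.
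\end{equation}
It is the law of $X_{n+1}$ given $\cF_n$, and has mean $0$ and variance $n$
\cite{Ker93}. Its atoms are integers in $[-n,n]$ at mutual distances at least
$2$. We put $m_n=\max_x\mu_n(x)$ and $\chi(d)=1/(d^2-1)$.

If $X_{n+1}=x$, then \eqref{eq:G} gives
\begin{equation}\label{eq:Gupdate}
G_{n+1}(w)=G_n(w)\,\frac{(w-x)^2}{(w-x)^2-1}.
\end{equation}
Taking residues, we find $\mu_{n+1}(x)=0$ and
\begin{equation}\label{eq:muupdate}
\begin{aligned}
\mu_{n+1}(x\pm1)&=\pm\tfrac12G_n(x\pm1),\\
\mu_{n+1}(x')&=\mu_n(x')\big(1+\chi(x'-x)\big)\qquad(|x'-x|\ge2).
\end{aligned}
\end{equation}
For a real number $u$ that is not an atom of $\mu_n$, define
\[
M_n(u)=\mu_n\big((u,\infty)\big),\qquad
V_n(u)=\sum_{x<u<x'}\frac{\mu_n(x)\mu_n(x')}{x'-x+1}.
\]
For a convex corner $c$ we write $M_n(c)$ and $V_n(c)$ for the values at
$u(c)$.

\begin{proposition}[Conditional moments of the direction]
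\label{prop:moments}
For every convex corner $c$ of $\lambda^{(n)}$,
\[
\E_nZ(c)=M_n(c),\qquad\Var(Z(c)\mid\cF_n)=V_n(c).
\]
\end{proposition}

Given Proposition~\ref{prop:corner}, this follows from \cite{MS24}. We include
the short computation.

\begin{proof}
Condition on $\cF_n$, and write $\mu=\mu_n$, $u=u(c)$ and $Z=Z(c)$. The tableau
$P_n^\top$ is uniform among the tableaux of its shape with entries in $[0,1]$.
Insert two further independent uniform letters $y,y'$ into it. After
transposing back, the $u$-coordinates $X,X'$ of the new boxes have the law of
$(X_{n+1},X_{n+2})$. By Proposition~\ref{prop:corner} and \ref{f:bump}, the
event $y<Z$ equals $X>u$, and the event $y'<y$ equals $X'>X$. Hence
$\E_nZ=M_n(u)$. Also, by \eqref{eq:muupdate},
\begin{align*}
\E_nZ^2&=2\,\Prob(u<X<X'\mid\cF_n)\\
&=2\sum_{u<x<x'}\mu(x)\mu(x')\big(1+\chi(x'-x)\big)
+\sum_{x>u}\sum_{x'}\frac{\mu(x)\mu(x')}{x-x'+1}.
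\end{align*}
An unordered pair of atoms to the right of $u$, at distance $d$, has total
coefficient $2+2\chi(d)+\frac1{1-d}+\frac1{1+d}=2$. With the diagonal terms,
these pairs give $M_n(u)^2$. The remaining terms give $V_n(u)$.
\end{proof}

For a trajectory with direction $Z$, we write simply $M_n$ and $V_n$ for the
values at its position at time $n$. By Proposition~\ref{prop:moments}, $M_n$
and $M_n^2+V_n$ are martingales. Since $Z$ is a function of $T$, we have
$M_n\to M_\infty:=Z$ and $V_n\to0$ almost surely. Also,
\begin{equation}\label{eq:compensator}
\E_n\Delta V_n=-\E_n(\Delta M_n)^2.
\end{equation}

\subsection{The effect of adding one box}

\begin{lemma}[One-step estimates]
\label{lem:step}
Let $n\ge2$ and $x=X_{n+1}$. Consider a trajectory whose $u$-coordinate at time
$n$ is $u$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have
\[
|\Delta M_n|\le\frac{m_n}{|x-u|},\qquad
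|\Delta V_n|\le\frac{Cm_n^2\log n}{|x-u|}.
\]
\item Let a second trajectory be at $u'<u$, with martingale $M'$, and put
$D=M'-M$. Then $0\le D_{n+1}\le\frac43D_n$, and
\begin{gather}
\Delta D_n=\sum_{u'<x'<u}\mu_n(x')\chi(x'-x)
\qquad\text{if }x\notin(u',u),\label{eq:DeltaD}\\
\big|\E_n[\Delta M_n\,\Delta M'_n]\big|\le\frac{Cm_n^4\log n}{D_n}.
\label{eq:cross}
\end{gather}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=m_n$ and $\nu=\mu_{n+1}-\mu_n$. By \eqref{eq:muupdate}, $\nu$ has total
mass zero and is nonnegative away from $x$, and
\[
0\le\nu(x')\le\frac{2m}{(x'-x)^2}\qquad(x'\ne x).
\]
The trajectory moves only if $x=u\pm1$, in which case it moves to $x$. The
measure $\mu_{n+1}$ has no atom at $x$, and none at $u$ because $G_n(u)=0$. The
new values of $M$ and $V$ are therefore always $M_{n+1}(u)$ and $V_{n+1}(u)$.
Consequently
\begin{equation}\label{eq:DeltaM}
\Delta M_n=\begin{cases}
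\phantom{-}\sum_{x'>u}\mu_n(x')\chi(x'-x)&\text{if }x<u,\\[2pt]
-\sum_{x'<u}\mu_n(x')\chi(x'-x)&\text{if }x>u.
\end{cases}
\end{equation}
With $r=|x-u|$, the first bound follows from $\sum_{d>r}\chi(d)\le1/r$.

For the second bound, set $f(u)=0$ and
\[
f(a)=\sum_{a'>u}\frac{\mu_{n+1}(a')}{a'-a+1}\quad(a<u),\qquad
f(a)=\sum_{a'<u}\frac{\mu_n(a')}{a-a'+1}\quad(a>u).
\]
Then
\[
\Delta V_n=\sum_{x'}\nu(x')f(x')=\sum_{x'\ne x}\nu(x')\big(f(x')-f(x)\big).
\]
We have $0\le f\le Cm\log n$ everywhere, and $|f(x')-f(x)|\le Cm|x'-x|/r$ when
$|x'-x|\le r/2$. Splitting the sum at $|x'-x|=r/2$ proves (i).

Formula \eqref{eq:DeltaM} gives \eqref{eq:DeltaD}, and gives $\Delta D_n\le0$
if $x\in(u',u)$. Since $\chi\le\frac13$ in \eqref{eq:DeltaD} and
$D_{n+1}=\mu_{n+1}((u',u))$, we get $0\le D_{n+1}\le\frac43D_n$. Finally, the
left side of \eqref{eq:cross} is at most
\[
m^3\sum_{x\ne u,u'}\frac1{|x-u|\,|x-u'|}\le\frac{Cm^3\log n}{u-u'},
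\]
and $D_n\le m(u-u')$.
\end{proof}

By interlacing, $D_n=0$ exactly when the two trajectories have merged by time
$n$. Part (ii) thus includes the fact that trajectories keep their order
\cite[Lemma~2.5]{RS26}, which we use freely.

\section{A local semicircle law for the transition measure}
\label{sec:local}

From now on $\delta>0$ is small and fixed, constants may depend on it, and
times are assumed large. We write $A\lesssim B$, or $A=\tO(B)$, if
$|A|\le C(\log n)^CB$ for some constant $C$. In bounds expressed through a
starting time $t$, the logarithm is $\log t$.

We shall use Freedman's inequality \cite{Fre75}. If a martingale starts at $0$,
has increments bounded by $b$, and has total conditional variance at most $v$,
then its modulus ever reaches $a$ with probability at most
$2\exp(-a^2/(2v+2ab))$.

\subsection{The Cauchy transform}

Let $g_n$ be the Cauchy transform of the semicircle law on
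$[-2\sqrt n,2\sqrt n]$. In the upper half-plane it satisfies
\[
w=\frac1{g_n(w)}+ng_n(w),\qquad|g_n(w)|\le n^{-1/2}.
\]
Put $\kappa(w)=|\Im g_n(w)|/|g_n(w)|$ and $\ell=\log n$. Both $G_n$ and $g_n$
take values in the lower half-plane, on which we fix a branch of the logarithm.
The Cauchy transform $G$ of any probability measure satisfies
\begin{equation}\label{eq:ward}
|G'(w)|\le\frac{|\Im G(w)|}{\Im w},\qquad
|G''(w)|\le\frac{2|\Im G(w)|}{(\Im w)^2},
\end{equation}
because the integral of $|w-x|^{-2}$ against the measure is $|\Im G(w)|/\Im w$.

\begin{proposition}[Local semicircle law]
\label{prop:local}
There are events $\cG_n\in\cF_n$ with $\Prob(\cG_n)\ge1-e^{-c\ell^2}$ on which
\[
|\log G_n(w)-\log g_n(w)|\le\frac{C\ell^2}{\Im w}
\]
for all $w$ with $|w|\le n^2$ and $\kappa(w)\Im w\ge\ell^4$.
\end{proposition}

\begin{proof}
By \eqref{eq:ward}, the derivative of $\log G_n-\log g_n$ is bounded by
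$2/\Im w$. A union bound over a maximal $1$-separated subset of the domain,
which has $O(n^4)$ points, thus reduces the claim to a single $w$.

\step{Step 1: The characteristic.}
Put $g=g_n(w)$, $\kappa=\kappa(w)$ and $\beta=|\Im g|=\kappa|g|$. For
$0\le k\le n$ let
\[
w_k=\frac1g+kg,\qquad\eta_k=\Im w_k,\qquad L_k=\log G_k(w_k)-\log g.
\]
Then $w_n=w$, and $L_0=0$ since $G_0(w)=1/w$. Moreover
$\eta_k-\eta_{k+1}=\beta$ and $\ell^4\le\eta_k\le2n^2$, so
\begin{equation}\label{eq:sums}
\sum_{j\le i<k}\frac\beta{\eta_i}\le\log\frac{\eta_j}{\eta_k}\le C\ell,\qquad
\sum_{i<k}\frac\beta{\eta_i^2}\le\frac1{\eta_k},\qquad
\sum_{i<k}\frac\beta{\eta_i^3}\le\frac1{\eta_k^2}.
\end{equation}
Let $k_*$ be the first $k$ with $|L_k|>\kappa/\ell$, or $n$ if there is none.
For $k<k_*$ we have $|G_k(w_k)-g|\le2\beta/\ell$, and hence
$|\Im G_k(w_k)|\le(1+2/\ell)\beta$.

\step{Step 2: One increment.}
Let $k<k_*$. By \eqref{eq:ward}, on the segment $[w_k,w_{k+1}]$ the quantities
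$|G_k|$ and $|\Im G_k|$ vary by bounded factors, and
$(\log G_k)''=O(\kappa/\eta_k^2)$. Thus \eqref{eq:Gupdate} gives
\[
\Delta L_k=g\,\frac{G_k'(w_k)}{G_k(w_k)}+O\Big(\frac\beta{\eta_k^2}\Big)+\xi_k,
\qquad\xi_k=-\log\Big(1-\frac1{(w_{k+1}-X_{k+1})^2}\Big).
\]
Here $|\xi_k|\le C/\eta_k^2$ and $\E_k|\xi_k|^2\le C\beta/\eta_k^3$. Expanding
the logarithm,
\[
\E_k\xi_k=-G_k'(w_{k+1})+O(\beta/\eta_k^3)=-G_k'(w_k)+O(\beta/\eta_k^2).
\]
Therefore
\[
\Delta L_k=(e^{-L_k}-1)G_k'(w_k)+O(\beta/\eta_k^2)+(\xi_k-\E_k\xi_k).
\]
By \eqref{eq:ward} and Step~1, the first term has modulus at most
$(1+C/\ell)|L_k|\beta/\eta_k$.

\step{Step 3: Summation.}
Apply Freedman's inequality to the real and imaginary parts of
$\sum_{j<k\wedge k_*}(\xi_j-\E_j\xi_j)$, for each $k\le n$. By \eqref{eq:sums},
outside an event of probability $e^{-c\ell^2}$ all these sums have modulus at
most $\ell/\eta_k$. Then, for $k\le k_*$,
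\[
|L_k|\le\frac{2\ell}{\eta_k}
+\Big(1+\frac C\ell\Big)\sum_{j<k}\frac\beta{\eta_j}|L_j|.
\]
By \eqref{eq:sums} again,
\[
\prod_{j<i<k}\Big(1+\Big(1+\frac C\ell\Big)\frac\beta{\eta_i}\Big)
\le\Big(\frac{\eta_j}{\eta_k}\Big)^{1+C/\ell}\le C'\frac{\eta_j}{\eta_k}.
\]
The discrete Gronwall inequality now yields
\[
|L_k|\le\frac{2\ell}{\eta_k}
+C\sum_{j<k}\frac\ell{\eta_j}\cdot\frac\beta{\eta_j}\cdot\frac{\eta_j}{\eta_k}
\le\frac{C\ell^2}{\eta_k}.
\]
This is less than $\kappa/\ell$, because $\kappa\eta_k\ge\ell^4$. Hence
$k_*=n$, and the case $k=n$ is the claim.
\end{proof}

\subsection{Consequences for convex corners}

\begin{corollary}[Geometry near a corner]
\label{cor:local}
On $\cG_n$ we have $m_n\lesssim n^{-1/2}$. Moreover, on $\cG_n$ every convex
corner $c$ with $M=M_n(c)\in[\delta/2,1-\delta/2]$ has the following
properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $u(c)=\sqrt n\,q_M+\tO(1)$ and $v(c)=\sqrt n\,\Omega(q_M)+\tO(1)$.
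Consequently $\alpha(c)=M+\tO(n^{-1/2})$.
\item $V_n(c)=\sigma(M)^2n^{-1/2}+\tO(n^{-1})$.
\item The nearest atom of $\mu_n$ on each side of $u(c)$ is at distance
$\tO(1)$ and has mass $\gtrsim n^{-1/2}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Write $G=G_n$ and $g=g_n$. Both measures have mean $0$ and variance $n$, so
\begin{equation}\label{eq:far}
wG(w)=1+O(n/\eta^2),\qquad wg(w)=1+O(n/\eta^2)\qquad(\eta=\Im w).
\end{equation}
Given an atom $x$, continuity provides $\eta\le n$ with
$\kappa(x+i\eta)\eta=\ell^4$. At this point Proposition~\ref{prop:local} gives
\[
\mu_n(x)\le\eta\,|\Im G|\le2\eta\kappa|g|\le2\ell^4n^{-1/2}.
\]

\step{Step 1: Integrals along a vertical line.}
Let $u/\sqrt n$ lie in a fixed compact subset of $(-2,2)$, with $u$ at distance
at least $\frac12$ from the atoms. The profile of $\lambda^{(n)}$ is
$\omega(u)=\sum_i|u-x_i|-\sum_j|u-y_j|$, and it equals $v(c)+2$ at a convex
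corner $c$. Integrating term by term in \eqref{eq:G} gives
\begin{align}
M_n(u)&=\frac12-\frac1\pi\int_0^\infty\Re G(u+i\eta)\,d\eta,\label{eq:I1}\\
\omega(u)&=-\frac2\pi\int_0^\infty\log|\eta\,G(u+i\eta)|\,d\eta,\label{eq:I2}\\
\sum_{x<u<x'}\frac{\mu_n(x)\mu_n(x')}{x'-x}
&=-\frac1{2\pi}\int_0^\infty\Re\big(G(u+i\eta)^2\big)\,d\eta.\label{eq:I3}
\end{align}
The left side of \eqref{eq:I3} differs from $V_n(u)$ by
$O(m_n^2\ell)=\tO(n^{-1})$.

With $g$ in place of $G$, and with $a=u/\sqrt n$, the right sides become
\[
1-F(a),\qquad\sqrt n\,\Omega(a),\qquad\frac{(4-a^2)^{3/2}}{12\pi\sqrt n}.
\]
For the second value, note that $-g_1'/g_1=(w^2-4)^{-1/2}$ is the Cauchy
transform of the density $\Omega''/2$, so that
$\log g_1(w)=-\frac12\int\log(w-s)\,\Omega''(s)\,ds$. For the third, use
$g_1^2\,dw=(g_1^2-1)\,dg_1$ and $g_1(2\cos\vartheta+i0)=e^{-i\vartheta}$; the
integral for $n=1$ is then $-\frac43\sin^3\vartheta$.

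\step{Step 2: Comparison.}
On this vertical line $\kappa$ is bounded below. So
Proposition~\ref{prop:local} applies for $\ell^5\le\eta\le n$, while
\eqref{eq:far} applies for $\eta\ge n$. For $\eta\le\ell^5$ we have
$|G|\le Cm_n\ell\lesssim n^{-1/2}$, and \eqref{eq:ward} gives
$|\log G-\log g|\le1+2\log(\ell^5/\eta)$. Replacing $G$ by $g$ therefore
changes \eqref{eq:I1}, \eqref{eq:I2} and \eqref{eq:I3} by $\tO(n^{-1/2})$,
$\tO(1)$ and $\tO(n^{-1})$, respectively. In particular,
\begin{equation}\label{eq:cdf}
M_n(u)=1-F(u/\sqrt n)+\tO(n^{-1/2}).
\end{equation}
As $M_n$ is monotone, \eqref{eq:cdf} at half-integers shows that the corners in
the statement have $u(c)/\sqrt n$ in a compact subset of $(-2,2)$. This proves
(i) and (ii). For the assertion on $\alpha$ we use that $a/\Omega(a)$ has
positive derivative on $(-2,2)$.

\step{Step 3: Neighbouring atoms.}
The bound on the distance in (iii) also follows from \eqref{eq:cdf} at
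half-integers. If $x$ is one of the two atoms, then \eqref{eq:G} gives
\[
\frac{|G(x+i)|}{\mu_n(x)}\le\prod_j\Big|1+\frac i{x-y_j}\Big|
\le\prod_{d\ge1}(1+d^{-2})<4.
\]
By \eqref{eq:ward}, $|G(x+i)|\ge\ell^{-5}|G(x+i\ell^5)|\gtrsim n^{-1/2}$.
\end{proof}

\section{Fluctuations of trajectories and trees}
\label{sec:single}

\subsection{Brownian approximation}

On $\cG_n$, Lemma~\ref{lem:step} and the bound $m_n\lesssim n^{-1/2}$ show that
a trajectory at $u$ satisfies
\begin{equation}\label{eq:jumps}
|\Delta M_n|+\sqrt n\,|\Delta V_n|\lesssim\frac{n^{-1/2}}{|X_{n+1}-u|},
\qquad\E_n\frac1{|X_{n+1}-u|}\lesssim n^{-1/2}.
\end{equation}
In particular, for each fixed $p\ge1$,
\begin{equation}\label{eq:pmoments}
\E_n\big(|\Delta M_n|+\sqrt n\,|\Delta V_n|\big)^p\lesssim n^{-(p+1)/2}.
\end{equation}

Fix a starting time $t$. Let $\theta=\theta_t$ be the first $n\ge t$ at which
either $\cG_n$ fails, or the trajectory of some convex corner of
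$\lambda^{(t)}$ has $|M_n-M_t|>t^{-1/5}$. Until the first failure of $\cG_n$,
each of these at most $t$ martingales has increments $\tO(t^{-1/2})$ and total
conditional variance $\tO(t^{-1/2})$. Proposition~\ref{prop:local} and
Freedman's inequality give
\begin{equation}\label{eq:theta}
\Prob(\theta_t<\infty)=O(t^{-A})\qquad\text{for every }A.
\end{equation}

\begin{lemma}[Brownian approximation]
\label{lem:BM}
Consider the trajectory of an $\cF_t$-measurable convex corner of
$\lambda^{(t)}$. On an extension of the probability space there is a standard
Brownian motion $B$, independent of $\cF_t$, such that the event
\[
M_t\in[\delta,1-\delta],\qquad
\sup_{t\le n\le\infty}\Big|\frac{t^{1/4}(M_n-M_t)}{\sigma(M_t)}
-B\big(1-\sqrt{t/n}\big)\Big|>t^{-1/20}
\]
has probability $O(t^{-1/5})$.
\end{lemma}

\begin{proof}
Work on the event $M_t\in[\delta,1-\delta]$, and stop all processes at
$\theta$. By \eqref{eq:compensator},
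\[
\sum_{k=t}^{n-1}\E_k(\Delta M_k)^2
=V_t-V_n+\sum_{k=t}^{n-1}(\Delta V_k-\E_k\Delta V_k).
\]
The last sum is a martingale of total variance $\tO(t^{-3/2})$, by
\eqref{eq:pmoments}. If $\theta=\infty$, Corollary~\ref{cor:local}(ii) gives
$V_n=\sigma(M_t)^2n^{-1/2}+O(t^{-7/10})$ for all $n\ge t$.

Skorokhod's embedding \cite[Appendix~I]{HH80}, applied to the successive
conditional laws, represents $t^{1/4}(M_n-M_t)/\sigma(M_t)$ as $B(S_n)$. The
conditional mean of $\Delta S_n$ is the conditional variance of the embedded
increment. The conditional second moment of $\Delta S_n$ is at most a constant
times the conditional fourth moment of that increment. By \eqref{eq:pmoments},
$S_n$ minus its compensator is thus a martingale of total variance
$\tO(t^{-1/2})$.

Doob's inequality for these two martingales, together with \eqref{eq:theta},
shows that
\[
\sup_{n\ge t}\big|S_n-(1-\sqrt{t/n})\big|\le t^{-1/8}
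\]
outside an event of probability $\tO(t^{-1/4})$. The Brownian modulus of
continuity finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lil}}

There are countably many boxes, and no direction equals $0$ or $1$. It is
therefore enough to treat the trajectory of a fixed box, and the tree $\tau$
containing it, on the event that the direction $Z$ lies in
$(3\delta,1-3\delta)$. Almost surely $\cG_n$ holds for all large $n$. For $R>1$
put
\[
t_k=\lfloor R^k\rfloor,\qquad r_k=\sigma(M_{t_k})\,t_k^{-1/4}\sqrt{2\log k}.
\]
At stage $k$ we work on the $\cF_{t_k}$-measurable event that the trajectory
has started and $M_{t_k}\in[2\delta,1-2\delta]$. This holds for all large $k$.
The error probabilities of Lemma~\ref{lem:BM} are summable along $(t_k)$.

\step{Step 1: The upper bound for the whole tree.}
Fix $\epsilon\in(0,\frac14)$. For each integer $|j|\le4/\epsilon$, let $c_j$ be
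a convex corner of $\lambda^{(t_k)}$ with $M_{t_k}(c_j)$ closest to
$M_{t_k}+j\epsilon r_k$. The discrepancy is at most $m_{t_k}=o(r_k)$. Let $M^j$
be the martingale of the trajectory of $c_j$; thus $M^0=M$. By
Lemma~\ref{lem:BM}, the inequality
\begin{equation}\label{eq:lil1}
|Z(c_j)-M^j_{t_k}|\le(1+\epsilon)r_k
\end{equation}
fails with probability $O(k^{-1-\epsilon})$. If $R$ is close enough to $1$,
then
\begin{equation}\label{eq:lil2}
\max_{t_k\le n\le t_{k+1}}|M^j_n-M^j_{t_k}|\le\epsilon r_k
\end{equation}
fails with probability $O(k^{-2})$. Almost surely, both hold for all $j$ once
$k$ is large.

By \eqref{eq:lil1} for $j=0$, some $j$ satisfies
\[
Z+(1+\epsilon)r_k<M^j_{t_k}\le Z+(1+3\epsilon)r_k.
\]
For this $j$, \eqref{eq:lil1} gives $Z(c_j)>Z$. Let $b\in\tau$ have entry
$n\in[t_k,t_{k+1}]$, so that $b$ is a convex corner of $\lambda^{(n)}$. Since
trajectories keep their order, \eqref{eq:lil2} gives
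\[
M_n(b)<M^j_n\le Z+(1+4\epsilon)r_k.
\]
Symmetrically, $M_n(b)>Z-(1+4\epsilon)r_k$. Now
$\alpha(b)=M_n(b)+\tO(n^{-1/2})$ by Corollary~\ref{cor:local}(i), and
\[
r_k\le(R^{1/4}+o(1))\,\sigma(Z)\,n^{-1/4}\sqrt{2\log\log n}.
\]
Letting $R\downarrow1$ and $\epsilon\downarrow0$ proves the upper bound for
both signs.

\step{Step 2: The lower bound along the trajectory.}
Now take $R$ large. By Lemma~\ref{lem:BM}, the conditional probability given
$\cF_{t_k}$ of
\[
M_{t_k}-M_{t_{k+1}}>(1-R^{-1/2})r_k
\]
is $k^{-(1-R^{-1/2})+o(1)}$, up to errors with summable expectations. By the
conditional Borel--Cantelli lemma, this event occurs infinitely often.
Inequality \eqref{eq:lil1} did not require $R$ to be near $1$, and it gives
$|Z-M_{t_{k+1}}|\le3R^{-1/4}r_k$ for large $k$. Hence
\[
M_{t_k}-Z\ge(1-4R^{-1/4})r_k\qquad\text{infinitely often}.
\]
Let $b$ be the position of the trajectory at time $t_k$. It is also the
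position at time $T_b$. Corollary~\ref{cor:local}(i), applied to $v(b)$ at both
times, gives $T_b\sim t_k$. It also gives $\alpha(b)=M_{t_k}+o(r_k)$. Letting
$R\to\infty$ proves the lower bound for the plus sign, and the other sign is
symmetric.\qed

\subsection{The second class particle}

Let $u_n$ be the $u$-coordinate at time $n$ of the trajectory of the origin,
with $u_0=0$. This is the second class particle of \cite{RS15}. The next result
is not needed later.

\begin{corollary}[Brownian fluctuations of the jeu de taquin path]
\label{cor:second}
Put $q=q_{z_1}$. As $t\to\infty$, the process
\[
r\longmapsto\frac{u_{\lfloor r^2t\rfloor}-qr\sqrt t}
{t^{1/4}\big(\frac\pi3\sqrt{4-q^2}\big)^{1/2}}\qquad(r\ge0)
\]
converges in distribution, locally uniformly, to a standard Brownian motion.
\end{corollary}

\begin{proof}
As $\delta$ is arbitrary, we may work on the event
$z_1\in(2\delta,1-2\delta)$. By Corollary~\ref{cor:local}(i), almost surely
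\[
u_n-q\sqrt n=(1+o(1))\frac{\sqrt n\,(z_1-M_n)}{F'(q)}+\tO(1),
\]
and $\sigma(z_1)^2/F'(q)^2=\frac\pi3\sqrt{4-q^2}$. Apply Lemma~\ref{lem:BM} at
time $\lfloor\epsilon^2t\rfloor$, and put $\widetilde B(s)=B(1)-B(1-s)$. On
compact subsets of $[\epsilon,\infty)$, the process differs by $o(1)$ in
probability from $r\epsilon^{-1/2}\widetilde B(\epsilon/r)$. By time inversion,
this has the law of a standard Brownian motion there.

For $r\le\epsilon$, apply the lemma at those times
$t_k=\lfloor4^{-k}\epsilon^2t\rfloor$, $k\ge1$, which exceed a large constant
$A$. With probability tending to $1$ as $A\to\infty$, uniformly in $t$ and
$\epsilon$, we have $\sup_{n\ge t_k}|z_1-M_n|\le Ak\,t_k^{-1/4}$ for all these
$k$. The process is then $O(A\sqrt\epsilon)+o(1)$ on $[0,\epsilon]$.
\end{proof}

\section{Coalescence and the number of trees}
\label{sec:pairs}

Fix $t$, and list the convex corners $c_1,c_2,\ldots$ of $\lambda^{(t)}$ in
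increasing order of $M_t$. Let $M^j$ and $V^j$ be the processes attached to the
trajectory of $c_j$. We call the pair $c_j,c_{j+1}$ the \emph{gap} $j$, and put
\[
D^j_n=M^{j+1}_n-M^j_n,\qquad W^j_n=V^j_n+V^{j+1}_n.
\]
Each $D^j$ is a nonnegative martingale, and the numbers $D^j_t$ are the masses
of distinct atoms of $\mu_t$. The nonzero limits $D^j_\infty$ are exactly the
spacings between consecutive points of $\cZ_t$.

A gap is a \emph{bulk gap} if $M^j_t\in[\delta,1-\delta]$. It is \emph{open} at
time $n$ if $D^j_n>0$ and $n<\theta$. Before time $\theta$,
Corollary~\ref{cor:local} applies to both trajectories of a bulk gap.

\subsection{A first bound on survival}

\begin{lemma}[Most gaps close quickly]
\label{lem:close}
For a bulk gap $j$ and $n\ge t$,
\[
\Prob(j\text{ is open at time }n\mid\cF_t)
\lesssim\frac{t^{3/4}D^j_t}{\sqrt{\min(n-t+1,t)}}.
\]
Consequently, for fixed $\gamma>1$ and $C$,
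\begin{equation}\label{eq:opensum}
\sum_{n\ge t}\frac{(\log n)^C}{n^\gamma}\,
\Prob(j\text{ is open at time }n\mid\cF_t)\lesssim t^{5/4-\gamma}D^j_t.
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $j$. The case $n=t$ follows from $D_t\gtrsim t^{-1/2}$, and
the probability decreases in $n$. So let $t<n\le2t$.

Suppose the gap is open at a time $k\le2t$. Consider the two atoms next to one
of its trajectories. One of them, $x$, is outside the gap, and the other, $x'$,
is inside. By \eqref{eq:DeltaD} and Corollary~\ref{cor:local}(iii),
\[
\E_k(\Delta D_k)^2\ge\mu_k(x)\big(\mu_k(x')\chi(x'-x)\big)^2\ge a^2
\]
for a deterministic $a\gtrsim t^{-3/4}$.

Put $R=a\sqrt{n-t}$. We may assume $D_t<R$. Let $S$ be the minimum of $n$,
$\theta$, and the first time at which $D=0$ or $D\ge R$. By
Lemma~\ref{lem:step}(ii), $D_S\le\frac43R$. Optional stopping gives
\[
\Prob(D_S\ge R\mid\cF_t)\le D_t/R,\qquad
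a^2\,\E_t(S-t)\le\E_tD_S^2\le\tfrac43RD_t.
\]
If the gap is open at time $n$, then $D_S\ge R$ or $S=n$. The conditional
probability of this is at most $3D_t/R$.
\end{proof}

\subsection{Comparison with the heat equation}

Lemma~\ref{lem:close} loses logarithmic factors. We use it only to control the
errors in a more precise computation.

Let $\varphi\colon\R\to[-1,1]$ be odd and measurable. For a standard Gaussian
variable $\mathcal N$ put
\[
h(d,w)=\E\,\varphi(d+\sqrt w\,\mathcal N).
\]
Then $h$ is odd in $d$. For $w>0$ we have $\partial_wh=\frac12\partial_d^2h$
and, with constants independent of $\varphi$,
\begin{equation}\label{eq:heat}
|\partial_d^ih|\le C_iw^{-i/2},\qquad|\partial_d^2h|\le C|d|\,w^{-3/2}.
\end{equation}
The factor $|d|$ in the last bound comes from oddness. It will cancel the
denominator in \eqref{eq:cross}.

\begin{lemma}[An approximate martingale]
\label{lem:heat}
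Let $\cJ$ be an $\cF_t$-measurable set of bulk gaps, let $w_0\ge0$, and put
\[
H_n=\sum_{j\in\cJ}h\big(D^j_{n\wedge\theta},\,W^j_{n\wedge\theta}+w_0\big).
\]
Uniformly in $\varphi$ and $w_0$,
\begin{align}
\E_t\sum_{n\ge t}|\E_n\Delta H_n|&\lesssim\sum_{j\in\cJ}D^j_t,
\label{eq:drift}\\
\E_t\sum_{n\ge t}(\Delta H_n)^2&\lesssim t^{-1/4}/w_0\qquad(w_0>0).
\label{eq:qv}
\end{align}
\end{lemma}

\begin{proof}
Since $h(0,w)=0$, only the gaps open at time $n$ contribute to $\Delta H_n$.
For such a gap we drop the indices $j$ and $n$. By
Corollary~\ref{cor:local}(ii), $W\ge cn^{-1/2}$, and by \eqref{eq:jumps},
$|\Delta W|\lesssim n^{-1}$.

\step{Step 1: The drift.}
Taylor's formula and \eqref{eq:heat} give
\begin{align*}
\Delta h={}&\partial_dh\,\Delta D
+\tfrac12\partial_d^2h\,\big(\Delta W+(\Delta D)^2\big)\\
&+O\Big(n^{3/4}\big(|\Delta D|^3+|\Delta D||\Delta W|\big)+n(\Delta W)^2\Big).
\end{align*}
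The first term has conditional mean zero. By \eqref{eq:pmoments}, the remainder
has conditional mean $\tO(n^{-5/4})$. By \eqref{eq:compensator} and
\eqref{eq:cross},
\[
\E_n\big[\Delta W+(\Delta D)^2\big]
=-2\,\E_n[\Delta M^j\Delta M^{j+1}]=\tO(n^{-2}/D),
\]
whereas $|\partial_d^2h|\le Cn^{3/4}D$. Thus $|\E_n\Delta h|\lesssim n^{-5/4}$
for each open gap. Now \eqref{eq:opensum} with $\gamma=5/4$ proves
\eqref{eq:drift}.

\step{Step 2: The quadratic variation.}
Let $A_n$ be the number of gaps in $\cJ$ that are open at time $n$. Their
trajectories occupy at most $2A_n$ distinct $u$-coordinates, and each of these
bounds at most two open gaps. Let $\Sigma$ be the sum of $1/|X_{n+1}-u|$ over
these coordinates. They are distinct integers, so $\Sigma\lesssim1$. By
\eqref{eq:jumps}, $\E_n\Sigma\lesssim n^{-1/2}A_n$. For each open gap,
\eqref{eq:heat} gives
\[
|\Delta h|\le Cw_0^{-1/2}\big(|\Delta D|+n^{1/4}|\Delta W|\big).
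\]
Hence $|\Delta H_n|\lesssim(nw_0)^{-1/2}\Sigma$, and
$\E_n(\Delta H_n)^2\lesssim n^{-3/2}A_n/w_0$. Since $\sum_jD^j_t\le1$, the
bound \eqref{eq:opensum} with $\gamma=3/2$ proves \eqref{eq:qv}.
\end{proof}

\subsection{Directions away from the axes}

Define
\[
p_z(y)=\frac y{2\sqrt\pi\,\sigma(z)^3}\exp\Big(-\frac{y^2}{4\sigma(z)^2}\Big)
\qquad(y>0).
\]
The substitution $s=\varrho(z)y$ turns $p_z(y)\,dy$ into
$\varrho(z)\cdot\frac\pi2se^{-\pi s^2/4}\,ds$.

\begin{proposition}[Spacings in the bulk]
\label{prop:bulk}
Let $I\subset(0,1)$ be a compact interval, and let $\psi$ be a bounded
Lipschitz function on $[0,\infty)$. Put
$\Lambda=t^{1/4}\int_I\int_0^\infty\psi(y)p_z(y)\,dy\,dz$. Then
\[
\E\,\Big|\sum_{\zeta\in\cZ_t\cap I}\psi\big(t^{1/4}(\zeta^+-\zeta)\big)
-\Lambda\Big|=O(t^{2/9}).
\]
\end{proposition}

\begin{proof}
By linearity, we may assume that $|\psi|\le1$ and that either $\psi\equiv1$ or
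$\psi(0)=0$. Choose $\delta$ with $I\subset[2\delta,1-2\delta]$, and take
\[
\varphi(d)=\sgn(d)\,\psi(t^{1/4}|d|),\qquad
\cJ=\{j:M^j_t\in I\},\qquad w_1=t^{-7/12}.
\]
Put $S(w)=\sum_{j\in\cJ}h(D^j_\infty,w)$, so that
$S(0)=\sum_{j\in\cJ}\varphi(D^j_\infty)$. All sums below are bounded by $t$, so
the event $\theta<\infty$ contributes negligibly, by \eqref{eq:theta}.

\step{Step 1: The initial value.}
Let $0<w_0\le w_1$ and assume $\theta>t$. By oddness and \eqref{eq:heat},
\[
h(d,w)=d\int_0^\infty\varphi(y)\,
\frac{2y\,e^{-y^2/(2w)}}{\sqrt{2\pi}\,w^{3/2}}\,dy+O(d^3w^{-3/2}).
\]
By Corollary~\ref{cor:local}, $D^j_t\lesssim t^{-1/2}$ and
\[
W^j_t+w_0=2\sigma(M^j_t)^2\,t^{-1/2}\big(1+O(t^{-1/12})\big).
\]
The term of $H_t$ with index $j$ is therefore
\[
D^j_t\Big(t^{1/4}\int_0^\infty\psi(y)\,p_{M^j_t}(y)\,dy+O(t^{1/6})\Big).
\]
Summing over $j$ gives a Riemann sum of mesh $\tO(t^{-1/2})$. Hence
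$H_t=\Lambda+O(t^{1/6})$.

\step{Step 2: The final value.}
If $\theta=\infty$, then $H_n\to S(w_0)$. Decompose $H$ into its drift and a
martingale. By Lemma~\ref{lem:heat}, and since $(t^{-1/4}/w_1)^{1/2}=t^{1/6}$,
\begin{equation}\label{eq:S}
\sup_{0<w_0\le w_1}|\E S(w_0)-\Lambda|\lesssim t^{1/6},\qquad
\E|S(w_1)-\Lambda|\lesssim t^{1/6}.
\end{equation}

\step{Step 3: Removing the smoothing.}
If $\psi\equiv1$, then $h(d,w)=\erf(d/\sqrt{2w})$, so $S(w_0)$ increases to
$S(0)$ as $w_0\downarrow0$. The first bound in \eqref{eq:S} gives
\[
\E|S(0)-S(w_1)|=\E S(0)-\E S(w_1)\lesssim t^{1/6}.
\]
It also shows that the expected number of $j\in\cJ$ with $D^j_\infty>0$ is
$O(t^{1/4})$.

If $\psi(0)=0$, then $\varphi$ has Lipschitz constant $O(t^{1/4})$. So
$|h(d,w_1)-\varphi(d)|$ is $O(t^{-1/24})$, and it vanishes at $d=0$. Thus
$\E|S(0)-S(w_1)|=O(t^{5/24})$. In both cases $\E|S(0)-\Lambda|=O(t^{2/9})$.

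\step{Step 4: The ends of the interval.}
If $\theta=\infty$, the sum in the statement is the sum of
$\varphi(D^j_\infty)$ over the gaps with $Z(c_j)\in I$. It differs from $S(0)$
only through gaps that stay open forever and have $M^j_t$ within $t^{-1/5}$ of
an endpoint of $I$. By Lemma~\ref{lem:close}, their expected number is
$\tO(t^{1/4-1/5})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:count}}

The substitution $q=q_z$ gives the value of the constant:
\[
\int_0^1\varrho(z)\,dz=\frac{\sqrt3}\pi\int_{-2}^2\frac{dq}{(4-q^2)^{1/4}}
=\frac{\sqrt6}\pi\,\mathrm B\Big(\frac12,\frac34\Big)
=4\sqrt{\frac6\pi}\,\frac{\Gamma(3/4)}{\Gamma(1/4)}.
\]

\step{Step 1: Directions near the axes.}
Here we use Theorem~\ref{thm:knuth} in place of analytic estimates. Let $I$ be
$[0,\delta)$ or $(1-\delta,1]$. The terms of $(z_n)$ that lie in $I$ form,
after rescaling, another i.i.d.\ uniform sequence. Let $N^I$ be its counting
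process, which has the same law as $N$.

Suppose a word Knuth equivalent to $z_1\cdots z_t$ begins with a letter in $I$.
Then its restriction to $I$ begins with the same letter. By
Theorem~\ref{thm:knuth} and \ref{f:restrict},
\[
|\cZ_t\cap I|\le N^I\big(\#\{n\le t:z_n\in I\}\big).
\]
Outside an event of exponentially small probability, the right side is at most
$N^I(\lfloor2\delta t\rfloor)$.

Take $\delta$ so small that $2(2\delta)^{2/9}<1$. Define $A$ and $e(t)$ by
\[
A=K+2(2\delta)^{1/4}A,\qquad e(t)=\E\big(N(t)-At^{1/4}\big)_+,
\]
where $N(0)=0$. Proposition~\ref{prop:bulk}, for $[\delta,1-\delta]$ and
$\psi\equiv1$, now gives
\[
e(t)\le Ct^{2/9}+2\,e(\lfloor2\delta t\rfloor).
\]
By induction, $e(t)=O(t^{2/9})$. Note that $A\to K$ as $\delta\to0$.

\step{Step 2: The number of trees.}
Let $t_k=k^{40}$, so that $\sum_kt_k^{2/9-1/4}<\infty$. By Markov's inequality
and the Borel--Cantelli lemma, Step~1 gives
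$\limsup_kN(t_k)/t_k^{1/4}\le K$ almost surely. In the same way,
Proposition~\ref{prop:bulk} gives $\liminf_kN(t_k)/t_k^{1/4}\ge K$. As $N$ is
nondecreasing and $t_{k+1}/t_k\to1$, we obtain $N(t)/t^{1/4}\to K$ almost
surely.

The positive part of $N(t)/t^{1/4}-K$ tends to $0$ in $L^1$ by Step~1, and the
negative part does so by bounded convergence.

\step{Step 3: Directions and spacings.}
Consider the measure that gives mass $t^{-1/4}$ to each pair
$(\zeta,t^{1/4}(\zeta^+-\zeta))$ with $\zeta\in\cZ_t$. Apply
Proposition~\ref{prop:bulk} to rational intervals and to a countable dense
family of compactly supported functions $\psi$. It follows that, along $(t_k)$,
this measure converges almost surely to $p_z(y)\,dy\,dz$, vaguely on
$(0,1)\times[0,\infty)$. By Step~2 the total masses converge too, so the
convergence is weak.

Between times $t_k$ and $t_{k+1}$ only $o(t_k^{1/4})$ directions are added.
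Each creates one spacing and changes at most one other. The convergence thus
holds along all $t$. The continuous map $(z,y)\mapsto(z,\varrho(z)y)$ brings it
to the stated form.\qed

\section{Convergence to the Brownian web}
\label{sec:web}

Fix $z\in(2\delta,1-2\delta)$. By \eqref{eq:theta}, with probability tending to
$1$ we have $\theta_n=\infty$ for all $n\ge\sqrt t$. Both $\alpha$ and $M_n$
are monotone along the convex corners of $\lambda^{(n)}$. By
Corollary~\ref{cor:local}(i), we may therefore replace $\alpha(b)$ by $M_n(b)$
in \eqref{eq:scaling}. This moves the paths that start in a given compact set
by $\tO(t^{-1/4})$, and does not move their endpoints.

Fix a countable dense set $\mathcal S\subset(-\infty,0)$ containing the times
that appear in Theorem~\ref{thm:web}. For $p=(y,s)\in\Q\times\mathcal S$, let
$Y^t_p$ be the rescaled trajectory started at time $\lfloor t/s^2\rfloor$ from
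the convex corner whose rescaled position is nearest to $y$.

\subsection{Finitely many trajectories}

\begin{lemma}[Coalescing Brownian motions]
\label{lem:fdd}
Any finitely many of the paths $Y^t_p$ converge jointly in distribution to
coalescing standard Brownian motions $Y_p$ started from the points $p$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:BM}, each path converges to a Brownian motion, so the family
is tight. Stop the paths when $\cG_n$ first fails after the earliest starting
time. Their increments are then martingale differences of size $\tO(t^{-1/4})$.
For martingales with uniformly bounded jumps, every limit in distribution is a
local martingale in its own filtration, and the quadratic covariations converge
jointly with the processes \cite[Sections~VI.6 and IX.1]{JS03}. We apply this
to the vector of paths, along a convergent subsequence.

Let $Y,Y'$ be two of the discrete paths, and let $f$ be continuous with compact
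support in $\R\setminus\{0\}$. Consider
\[
\sum_nf(Y_n-Y'_n)\,\Delta Y_n\,\Delta Y'_n.
\]
By \eqref{eq:cross}, the conditional means of the terms have absolute sum
$\tO(t^{-1/4})$. By \eqref{eq:pmoments}, their conditional variances have sum
$\tO(t^{-1/2})$. So in the limit the covariation of two paths is constant while
they are apart.

Once both paths have started, their difference is a local martingale that does
not change sign. It therefore stays at zero after reaching it. The covariation
is thus zero until the paths meet, and grows at unit rate afterwards. This is
the martingale characterization of coalescing Brownian motions; see
\cite{NT15}.
\end{proof}

By Skorokhod's representation theorem, we may assume along any sequence
$t\to\infty$ that almost surely $Y^t_p\to Y_p$ for all
$p\in\Q\times\mathcal S$. We take $\cW$ to be the closure of the family
$(Y_p)$.

\subsection{All trajectories from a common time}

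Fix $s\in\mathcal S$, a time $s'\in(s,0]$, and a positive integer $R$. Consider
all convex corners at time $n_0=\lfloor t/s^2\rfloor$ that lie weakly between
the starting corners of $Y^t_{(-R,s)}$ and $Y^t_{(R,s)}$. Let $A^t$ be the set
of rescaled positions of their trajectories at time
$n_1=\lfloor t/s'^2\rfloor$, where $n_1=\infty$ if $s'=0$. Let
\[
A=\{Y_{(y,s)}(s'):y\in\Q\cap[-R,R]\}.
\]
This set is almost surely finite \cite{Arr79}.

\begin{lemma}[No extra points]
\label{lem:extra}
The Hausdorff distance between $A^t$ and $A$ tends to $0$ in probability. If
$s'=0$, then also $\Prob(|A^t|=|A|)\to1$.
\end{lemma}

\begin{proof}
For $d>0$ put $\phi(d)=\erf\big(d/(2\sqrt{|s'|})\big)$, read as $1$ if $s'=0$,
and put $\phi(0)=0$. For a finite set $E\subset\R$, let $\Psi(E)$ be the sum of
$\phi$ over the spacings of $E$. By concavity, $\Psi$ increases under
inclusion. Adding a point inside the convex hull of $E$, at distance at least
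$\epsilon$ from $E$, increases $\Psi$ by at least
$2\phi(\epsilon)-\phi(2\epsilon)>0$.

The number $\phi(d)$ is the probability that two web paths at distance $d$ at
time $s'$ have not merged by time $0$. For two paths at distance $d$ at time
$s$, the mean of $\phi$ of their distance at time $s'$ is therefore
$\erf\big(d/(2\sqrt{|s|})\big)$. Refining a grid in $[-R,R]$ and using monotone
convergence, we get
\[
\E\Psi(A)=\frac{2R}{\sqrt{\pi|s|}}.
\]

Now apply Lemma~\ref{lem:heat} with starting time $n_0$, with $\varphi=\sgn$
and $w_0=0$, to the gaps between the chosen corners. On $\cG_{n_0}$ their total
initial mass is $(2R+o(1))\sigma(z)t^{-1/4}$. So the drift in \eqref{eq:drift}
is $o(1)$, and Corollary~\ref{cor:local}(ii) gives
$H_{n_0}=2R/\sqrt{\pi|s|}+o(1)$. If $s'<0$ and $\theta_{n_0}=\infty$, the same
corollary gives $H_{n_1}=(1+o(1))\Psi(A^t)$, with a uniform error. If $s'=0$,
we instead take $w_0>0$, let $n\to\infty$, and then let $w_0\downarrow0$. In
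both cases $\E\Psi(A^t)\to\E\Psi(A)$.

Every point of $A$ is a limit of points of $A^t$, so
$\liminf\Psi(A^t)\ge\Psi(A)$ almost surely. Together with convergence of the
means, this gives $\Psi(A^t)\to\Psi(A)$ in $L^1$. The extreme points of $A^t$
converge to those of $A$. The first paragraph now excludes, with probability
tending to $1$, any point of $A^t$ at distance $2\epsilon$ or more from $A$. If
$s'=0$, then $\Psi(E)=|E|-1$, which gives the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:web}}

It suffices to prove almost sure convergence along a subsequence of our
arbitrary sequence. We choose it so that the conclusions of
Lemma~\ref{lem:extra} hold almost surely for all $R$ and all $s<s'$ in
$\mathcal S\cup\{0\}$.

\step{Step 1: The sets of directions.}
Take $s'=0$. By order preservation, $A^t$ is the part of $\xi^t_s$ between
$Y^t_{(-R,s)}(0)$ and $Y^t_{(R,s)}(0)$, and the same holds for $A$ and $\xi_s$.
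Since $Y_{(\pm R,s)}(0)\to\pm\infty$ as $R\to\infty$, Lemma~\ref{lem:extra}
gives $\xi^t_s\to\xi_s$ vaguely.

\step{Step 2: Approximating web paths.}
The web paths starting in a compact set form a compact, hence equicontinuous,
family \cite{FINR04}. They can be approximated by finitely many of the $Y_p$,
and so by paths of $\cW^t$.

\step{Step 3: Approximating trajectories.}
Let $\pi^t\in\cW^t$ be paths whose starting points converge, along a
subsequence, to $(y_*,s_*)$ with $s_*<0$. Fix $\epsilon>0$. It is enough to
find a further subsequence along which $\pi^t$ is within $C\epsilon$ of a web
path.

By equicontinuity, there is $\gamma<\min(\epsilon,|s_*|)$ such that the web
paths passing near $(y_*,s_*)$ oscillate by less than $\epsilon/4$ during
$[s_*-\gamma,s_*+\gamma]$. Choose two of the paths $Y_p$ that start in this
time interval before $s_*$, near $y_*-\epsilon/2$ and $y_*+\epsilon/2$. Their
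discrete versions confine $\pi^t$ to $(y_*-\epsilon,y_*+\epsilon)$ until time
$s_*+\gamma$.

Choose $s<s'$ in $\mathcal S\cap(s_*,s_*+\gamma)$. By Lemma~\ref{lem:extra},
along a further subsequence $\pi^t(s')\to Y_p(s')$ for some $p=(y,s)$. Up to
time $s'$, both $\pi^t$ and $Y_p$ stay within $2\epsilon$ of $y_*$.

For each fixed $p$ and $s'$, the point $Y_p(s')$ is independent of the web
after time $s'$. So almost surely there are rationals $y_-<Y_p(s')<y_+$ for
which $Y_{(y_-,s')}$ and $Y_{(y_+,s')}$ stay within $\epsilon$ of each other.
After time $s'$ these two paths enclose $Y_p$, and their discrete versions
enclose $\pi^t$. Hence $\pi^t$ is eventually within $C\epsilon$ of $Y_p$.\qed

\section{Open problems}
\label{sec:open}

\subsection{Fluctuations of the number of trees}

Proposition~\ref{prop:bulk} saves a power of $t$ away from the axes, but our
treatment of the axes gives no rate in Theorem~\ref{thm:count}.
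Theorem~\ref{thm:web} suggests that $N(t)$ has Gaussian fluctuations of order
$t^{1/8}$, and the simulations in \cite{RS26} suggest that $\E N(t)-Kt^{1/4}$
is bounded. We have proved neither statement.

\subsection{The forest near the axes}

Theorem~\ref{thm:web} concerns a fixed $z\in(0,1)$. Since
$\varrho(z)\sim(\pi z)^{-1/2}$, one expects the smallest elements of $\cZ_t$ to
be of order $t^{-1/2}$. The corresponding boxes should lie in the first few
rows, where the Brownian description cannot apply. Does $\sqrt t\,\cZ_t$
converge to a point process on $(0,\infty)$?

\begin{thebibliography}{FINR04}

\bibitem[Arr79]{Arr79} R.~Arratia, \emph{Coalescing Brownian motions on the
line}, Ph.D. thesis, University of Wisconsin--Madison, 1979.

\bibitem[BOO00]{BOO00} A.~Borodin, A.~Okounkov and G.~Olshanski, Asymptotics of
Plancherel measures for symmetric groups, \emph{J. Amer. Math. Soc.} 13 (2000).

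\bibitem[BS06]{BS06} L.~V.~Bogachev and Z.~G.~Su, Central limit theorem for
random partitions under the Plancherel measure, arXiv:math/0607635.

\bibitem[FINR04]{FINR04} L.~R.~G.~Fontes, M.~Isopi, C.~M.~Newman and
K.~Ravishankar, The Brownian web: characterization and convergence,
\emph{Ann. Probab.} 32 (2004).

\bibitem[Fre75]{Fre75} D.~A.~Freedman, On tail probabilities for martingales,
\emph{Ann. Probab.} 3 (1975).

\bibitem[Ful97]{Ful97} W.~Fulton, \emph{Young Tableaux}, Cambridge University
Press, 1997.

\bibitem[HH80]{HH80} P.~Hall and C.~C.~Heyde, \emph{Martingale Limit Theory and
Its Application}, Academic Press, 1980.

\bibitem[HL19]{HL19} J.~Huang and B.~Landon, Rigidity and a mesoscopic central
limit theorem for Dyson Brownian motion for general $\beta$ and potentials,
\emph{Probab. Theory Related Fields} 175 (2019).

\bibitem[JS03]{JS03} J.~Jacod and A.~N.~Shiryaev, \emph{Limit Theorems for
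Stochastic Processes}, 2nd ed., Springer, 2003.

\bibitem[Ker93]{Ker93} S.~V.~Kerov, Transition probabilities of continual Young
diagrams and the Markov moment problem, \emph{Funct. Anal. Appl.} 27 (1993).

\bibitem[MŚ23]{MS23} M.~Marciniak and P.~Śniady, Fluctuations of Schensted row
insertion, arXiv:2302.03762.

\bibitem[MŚ24]{MS24} M.~Marciniak and P.~Śniady, Cumulants of threshold for
Schensted row insertion into random tableaux, arXiv:2407.06213.

\bibitem[NRS05]{NRS05} C.~M.~Newman, K.~Ravishankar and R.~Sun, Convergence of
coalescing nonsimple random walks to the Brownian web, \emph{Electron. J.
Probab.} 10 (2005).

\bibitem[NT15]{NT15} J.~Norris and A.~Turner, Weak convergence of the localized
disturbance flow to the coalescing Brownian flow, \emph{Ann. Probab.} 43
(2015).

\bibitem[RŚ15]{RS15} D.~Romik and P.~Śniady, Jeu de taquin dynamics on infinite
Young tableaux and second class particles, \emph{Ann. Probab.} 43 (2015),
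682--737.

\bibitem[RŚ26]{RS26} D.~Romik and P.~Śniady, Jeu de taquin forests and the
inverse infinite RSK correspondence, arXiv:2607.24018.

\bibitem[TZ11]{TZ11} R.~Tribe and O.~Zaboronski, Pfaffian formulae for one
dimensional coalescing and annihilating systems, \emph{Electron. J. Probab.} 16
(2011).

\bibitem[Urb26]{Urb26} Á.~Urbán, \emph{The Pólya Web}, Master's thesis,
Budapest University of Technology and Economics, arXiv:2601.12172.

\end{thebibliography}

\end{document}
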